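# One entire solution determines completeness: non-autonomous systems and a second-order Malmquist theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bustinduy and Giraldo proved that an autonomous polynomial system on ℂ² with one non-algebraic entire trajectory is complete. We extend this to time-dependent systems and to arbitrary affine surfaces. The proof gives a Malmquist theorem for algebraic differential equations of second order. It also proves Hayman's growth conjecture for their entire solutions. Finally, we show that the theorem of Bustinduy and Giraldo fails for entire vector fields, which answers their question.

## 1. Introduction

### Known results

Building on Brunella's classification of complete polynomial vector fields [Br1], Bustinduy and Giraldo [BG] proved that a polynomial vector field on ℂ² which is complete on one non-algebraic trajectory is complete. They asked whether a non-analytic trajectory similarly determines the completeness of an entire vector field.

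The strongest later result I know is due to Guillot [Gu], extending [GR]. A meromorphic vector field on a compact Kähler surface with one Zariski dense single-valued solution is, up to a bimeromorphic map, holomorphic or fibration-preserving. Complete fields on affine surfaces are studied in [KKL]. All these results concern autonomous equations on surfaces. In dimension three, Rebelo and Reis [RR] obtain structural results under the assumption that a large set of solutions is meromorphic.

Hayman [Ha] conjectured that entire solutions of second-order algebraic differential equations satisfy T(r,f) ≤ exp(r^c) for some c and all large r. This is known for homogeneous equations by work of Steinmetz (see [HL, Update 1.35]) and for various special families, such as those in [HW, CNW].

### New results

**Theorem 1.** Let γ be an entire solution of x′ = F(t,x), where F ∈ ℂ[t,x₁,…,xₙ]ⁿ. Let W ⊂ ℂ^{1+n} be the Zariski closure of its graph. If dim W ≤ 3, then every solution whose graph meets W is entire. In particular:

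(a) If a polynomial system x′ = F₁(t,x,y), y′ = F₂(t,x,y) has one entire solution whose components are algebraically independent over ℂ(t), then all its solutions are entire.

(b) An algebraic vector field on an irreducible affine surface, possibly singular, is complete if it is complete on one Zariski dense trajectory.

The theorem of [BG] is (b) for ℂ². Part (a) is a statement about Zariski dense trajectories in ℂ³, to which the results on surfaces do not apply. It is not enough that the solution be transcendental: the system x′ = x², y′ = y has the solution (0,eᵗ).

Theorem 1 rests on two structure theorems. Let k₀ ⊂ L = k₀(f₁,…,fₙ) be fields of meromorphic functions on ℂ, containing ℂ and closed under X = d/dt. Put T(r) = Σ T(r,fᵢ). Call L/k₀ *admissible* if, for each a ∈ k₀,

log r + T(r,a) = o(T(r))

outside a set of finite measure. This is automatic when k₀ = ℂ(t) ≠ L.

In §2 we define the *field of small functions* k. It is closed under X, algebraically closed in L, and satisfies k₀ ⊂ k ≠ L. So if tr.deg(L/k₀) ≤ 2, every element of k satisfies an algebraic differential equation of order at most one over k₀.

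**Theorem 2.** Let L/k₀ be admissible of transcendence degree at most 2. If the fᵢ are entire, each fᵢ satisfies a homogeneous linear differential equation over k.

**Theorem 3.** Let L/k₀ be admissible of transcendence degree at most 2. Over the algebraic closure k̄, the extension L/k has a smooth projective model S of one of the following types.

1. X is regular on S, that is, X(𝒪_S) ⊂ 𝒪_S.
2. S is a rational surface with −K_S nef, K_S² = 0 and h⁰(−jK_S) = 1 for all j ≥ 1, and X is regular outside the anticanonical curve.
3. S is a ℙ¹-bundle over an elliptic curve, −K_S is nef, and X has poles only on curves C with K_S·C = 0.

For first-order equations this is Malmquist's theorem; see [Er]. The surfaces of type 2 are the generalized rational Okamoto–Painlevé pairs of non-fibered type of [STT]. This class contains the spaces of initial conditions of the Painlevé equations.

**Corollary 4.** Let f be an entire solution of G(t,f,f′,f″) = 0, with G a nonzero polynomial. Then log M(r,f) ≤ exp(r^c) for some c and all large r.

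**Theorem 5.** There is an incomplete entire vector field on ℂ², without zeros, which is complete on a trajectory that is dense in ℂ².

General polynomial vector fields on ℂ³, where dim W can be 4, are not settled here.

### Method

We view L as the function field of a surface over k and show that the poles of X have height zero on a suitable model. This step adapts McQuillan's refined tautological inequality [Mc], including his use of infinitely many blow-ups, to a derivation that is not k-linear. We then study the polar divisor, as in [GR], using analogues of the index formulas in [Br2]. The classification of foliated surfaces is not used. The ultrafilter formalism follows the globally valued fields of Ben Yaacov and Hrushovski.

## 2. Heights

Fix an ultrafilter on (1,∞) containing every set whose complement has finite measure. All limits in r are taken along it. For f ∈ L the limit h(f) = lim T(r,f)/T(r) is finite. Define

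k = {f ∈ L : h(f) = 0}.

By the elementary properties of T and the lemma on the logarithmic derivative, k is a differential field, algebraically closed in L. It contains k₀. It differs from L because Σ h(fᵢ) = 1.

### Weil functions

Each s ∈ ℂ gives an *archimedean place* |f| = |f(s)| and a *finite place* |f| = exp(−ord_s f). We ignore discrete sets of archimedean places. For a function λ on places, with archimedean part λ^∞ and finite part λ⁰, put

$$m(\lambda)=\lim\frac1{T(r)}\int_0^{2\pi}\lambda^\infty(re^{i\theta})\frac{d\theta}{2\pi},\qquad \nu(\lambda)=\lim\frac1{T(r)}\sum_{|s|<r}\lambda^0(s)\log\frac r{\max(1,|s|)},$$

and h(λ) = m(λ) + ν(λ). Then h(log⁺|f|) = h(f), and h(log|f|) = 0 by Jensen's formula.

A finite sum ε = Σ log⁺|aⱼ| with aⱼ ∈ k is called *negligible*. It satisfies m(ε) = ν(ε) = 0 and takes integer values at finite places.

Let S be a smooth projective model of L/k. Cover S by finitely many affine open sets Uᵢ, and let uᵢⱼ be generators of k[Uᵢ]. By the Nullstellensatz there is a negligible ε such that every place is *centred* in some Uᵢ, meaning that log|uᵢⱼ| ≤ ε for all j.

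For a nonzero fractional ideal 𝔞 and a place centred in Uᵢ, put λ_𝔞 = −log max|g|. Here g runs over a fixed finite set of generators of 𝔞 on Uᵢ. Up to errors bounded by negligible functions, λ_𝔞 is independent of all choices, additive under products, decreasing in 𝔞, and compatible with pull-back. This is the usual construction of Weil functions [La, Ch. 10], whose proofs use only the Nullstellensatz and the triangle inequality.

We write h(𝔞), m(𝔞), ν(𝔞) for the values on λ_𝔞. A divisor D stands for the ideal 𝒪(−D), and a closed point p for 𝔪_p. Both m and ν are nonnegative on effective divisors and on ideals of 𝒪_S, and h vanishes on principal divisors.

If D ≥ 0 and f ∈ H⁰(S,D), then h(f) ≤ h(D). Hence

(1) D ≥ 0 and h(D) = 0 imply H⁰(S,jD) = k for all j ≥ 1.

In particular h(H) > 0 for ample H. If D is numerically trivial, then H + jD is ample for all j ∈ ℤ, so h(D) = 0. On a curve, h is therefore a positive multiple of the degree. On a surface, h(D) = α·D for a nonzero nef real class α. Degrees and intersection numbers are taken over k.

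Blowing up a closed point p replaces α² by α² − h(p)²/deg p, which is again nonnegative. So for any sequence of successive blow-ups at points p₁, p₂, …,

(2) Σ h(pᵢ)²/deg pᵢ < ∞.

### Poles of X

In étale coordinates zᵢ we have X = ∂ + Σ (Xzᵢ) ∂/∂zᵢ. Here ∂ is the regular derivation which extends X|_k and kills the zᵢ.

The *polar divisor* Q is the least effective divisor with X(𝒪_S) ⊂ 𝒪_S(Q). Its components are the *polar curves*. Locally, let δ be X multiplied by an equation of Q. A prime divisor {z = 0} is *invariant* if δz ∈ (z).

For a simple normal crossing (snc) divisor D, let J be the fractional ideal generated by 1, by X(𝒪_S), and by Xz/z for the local equations z of the components of D. Put μ = −λ_J. At a place centred in Uᵢ,

μ = log max(1, |u′ᵢⱼ|, |z′/z|).

The lemma on the logarithmic derivative controls the archimedean places. At a finite place, ord u′ᵢⱼ ≥ −2ε and ord(z′/z) ≥ −1. Hence

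(3) m(μ) = 0; μ ≤ max(1,2ε) at finite places; ν(μ) = 0 if D = 0.

**Lemma 6.** Suppose S is a curve. Then X is regular on S. If f ∈ L has finitely many poles in ℂ, then its poles on S are invariant, and f satisfies a homogeneous linear differential equation over k.

*Proof.* For D = 0 we have J = 𝒪(Q). So h(Q) = 0 by (3), and Q = 0.

If D = p is a non-invariant point, then J = 𝒪(p). So m(p) = 0 and ν(p) = h(p) > 0. As ν(log⁺|f|) = 0, the point p is not a pole of f. Therefore X preserves the finite-dimensional k-space H⁰(S, div_∞ f), which contains f. ∎

This proves Theorems 2 and 3 when tr.deg(L/k) = 1. In §§3–5 we assume tr.deg(L/k) = 2.

## 3. A model on which the poles have height zero

**Proposition 7.** Let a smooth projective model and a curve on it be given. After blow-ups, there is an snc divisor D containing supp Q and the preimage of the curve, such that h(Q) = 0 and m(C) = 0 for every non-invariant component C of D.

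*Proof.* By embedded resolution, start with an snc divisor D containing the required curves. Let D_n be the sum of its non-invariant components. Write J = 𝒪(P)·I, where I ⊂ 𝒪_S has finite colength. Comparing orders along each component gives

P = Q + D_n.

Near p ∈ D choose parameters z,w with D = {z = 0} (a *free point*) or D = {zw = 0} (a *corner*). Let g be the monomial defining P. Then I = (g,A,B), where

A = gXz/z, and B = gXw at a free point, B = gXw/w at a corner.

Let Σ be the set of closed points p with the following three properties:

- near p, the divisor P is a smooth reduced invariant curve {z = 0};
- Xz is a unit at p;
- zX(𝒪_p) ⊂ 𝔪_p.

The set Σ is finite, because zX induces a nonzero vector field on {z = 0}. It is disjoint from the zero set V(I). Put ℓ = dim_k 𝒪_S/I and σ = Σ_{p∈Σ} deg p.

*Step 1. We have*

(4) m(P) ≤ h(I) and h(Q) ≤ 2h(I) + Σ_{p∈Σ} h(p).

Up to negligible errors μ = λ_P − λ_I, so the first inequality follows from (3).

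For the second, spread out S, its charts, D, I, Σ and the functions gXuᵢⱼ, gXz/z over a finitely generated ℂ-subalgebra of k. Enlarge ε so that all elements of this algebra are holomorphic at s whenever ε vanishes at the finite place s. The other finite places contribute nothing to ν(μ), by (3).

If ε(s) = 0, then μ(s) ∈ {0,1}, and evaluation at s gives a point ξ of the specialized surface. Suppose that μ(s) = 1 and that ξ lies on the specialization of neither D_n nor V(I). Then ord_s g = μ(s) = 1. So ξ lies on exactly one component {z = 0} of P. This component is invariant and has coefficient one, and z has a simple zero at s. Thus z′(s) ≠ 0, while every zu′ᵢⱼ vanishes at s. These are the conditions defining Σ, so ξ lies on the specialization of Σ.

It follows that

h(P) − h(I) = ν(μ) ≤ h(D_n) + h(I) + Σ_{p∈Σ} h(p),

which proves (4).

*Step 2. The effect of one blow-up.* Let π blow up p ∈ D, and put 𝔪 = 𝔪_p. Let E be the exceptional curve, with local equation e. Replace D by its reduced preimage, and use primes for the new objects. Computing in the two standard charts gives

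J′ = J𝒪′ at a corner, and J′ = g⁻¹(g, A, B/e) at a free point.

If 𝔞 is an 𝔪-primary ideal of order d, its weak transform 𝔞^w = e^{−d}𝔞𝒪′ satisfies

(5) dim_k 𝒪′/𝔞^w ≤ dim_k 𝔪^d/𝔞 = dim_k 𝒪/𝔞 − (deg p)·d(d+1)/2.

Indeed, π_*(𝔪^d𝒪′) = 𝔪^d, and R¹π_*(𝔞𝒪′) = 0 because 𝔞𝒪′ is globally generated. So 𝔪^d/𝔞 surjects onto H⁰(𝔪^d𝒪′/𝔞𝒪′).

**(i) Let p ∈ V(I), and let d be the order of I at p.** If p is a corner, or if ord B > d, then I′ ⊃ I^w. So ℓ′ < ℓ by (5).

Otherwise p is free and ord B = d. Put 𝔞 = 𝔪I + (B). Then I′ = 𝔞^w and J′ = g⁻¹e^{d−1}I′. The module I/𝔞 has length at most 2, since it is killed by 𝔪 and generated by g and A. If d = 1 its length is at most 1, since 𝒪_p/(B) is then a discrete valuation ring. By (5), ℓ′ < ℓ if d ≥ 2, and ℓ′ ≤ ℓ if d = 1.

In this last case P′ = π\*P. The function gX(w/z) = B/z − (w/z)A does not vanish identically on E. So E has the same coefficient in Q′ and P′, which means that E is invariant. No point of E lies in Σ′, because A vanishes on E and P′ is singular at the new corner.

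**(ii) Let p ∈ Σ.** Then g = z and A is a unit, so J′ = z⁻¹𝒪′. Hence P′ = π\*P and ℓ′ = ℓ.

The divisor P′ is singular where E meets the strict transform of {z = 0}. On the rest of E use the coordinate w₁ = w/z. The restriction to E of

zXw₁ = (zXw)/z − Aw₁

is a polynomial in w₁ of degree at most one. If it is nonzero, then E is invariant and contains at most one point of Σ′, whose degree is deg p. If it is zero, then E is non-invariant and contains no point of Σ′. Thus σ′ ≤ σ, and equality forces E to be invariant.

*Step 3. Iteration.* Repeatedly blow up all points of V(I) ∪ Σ. If this set becomes empty, (4) finishes the proof. Otherwise, by Step 2, ℓ is eventually constant. From then on σ does not increase, so it too is eventually constant.

After that stage, P pulls back and every new exceptional curve is invariant. Thus P′ = π\*P and Q′ ≥ π\*Q. So m(P) stays constant and h(Q) does not decrease.

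The number and the degrees of the centres at each stage are bounded. By (2), their heights tend to zero. Since h(I) ≤ ℓ·max_{p∈V(I)} h(p), the right-hand sides of (4) tend to zero. Therefore m(P) = h(Q) = 0 once ℓ and σ have stabilized. As D_n ≤ P, the proposition follows. ∎

## 4. Polar divisors of square zero

In this section S is a surface over k̄. The derivation X extends uniquely to its function field.

**Proposition 8.** Let Γ be a connected snc curve on S. Let N be an effective divisor with support Γ such that N·C = 0 for every component C of Γ. Assume:

- h⁰(jN) = 1 for all j ≥ 1;
- every component of Γ is polar or non-invariant;
- no other polar curve meets Γ.

Then K_S·N = 0. Moreover, no invariant curve E ⊄ Γ with Γ + E snc meets Γ.

*Proof.* The divisor N is nef, N² = 0 and Q·N = 0. Riemann–Roch and the first assumption give K_S·N ≥ 0.

We use two index inequalities. If C = {z = 0} is non-invariant, the functions δz|_C define a nonzero section of 𝒪(Q+C)|_C. Hence

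(6) Q·C ≥ −C², with equality only if δz has no zero on C.

Now let Θ be an snc divisor of invariant curves, and let C be a polar component of Θ. Then δ induces a derivation of 𝒪_C. It is k̄-linear because the equation of Q vanishes on C, and it is nonzero by minimality of Q. It vanishes where C meets the other components of Θ. This gives a nonzero section of T_C ⊗ 𝒪(Q − (Θ−C))|_C, so

(7) Q·C ≥ (K_S + Θ)·C.

Both inequalities also hold on a surface with quotient singularities, with rational intersection numbers. One applies the same argument in the smooth orbifold charts, which are étale in codimension one. For (7), Θ must be snc in these charts.

*Claim: every component of Γ is invariant.* Suppose not, and let Θ be the sum of the invariant components. It is a proper part of Γ, so it is negative definite.

Successively contract components of Θ on which K + Θ is negative. These are steps of the log minimal model program. They end with a projective dlt pair (S′,Θ′) such that K_{S′} + Θ′ is nonnegative on each component of Θ′. The surface S′ has quotient singularities, and Θ′ is snc in the orbifold charts [KM, Chs. 3–4].

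Let Γ′, N′, Q′ be the images of Γ, N, Q. Then N is the pull-back of N′, and Q′·N′ = 0. Every component C of Γ′ has C² ≤ 0, with equality only if C = Γ′.

By (6) and (7), Q′·C ≥ 0 for every component C of Γ′. As Q′·N′ = 0, all these numbers vanish. No non-invariant component has been contracted, so we may take C non-invariant. Then (6) shows that C² = 0, that Γ′ = C, and that δz is a unit along C.

Work in an orbifold chart with C = {z = 0} and δ = z^qX. For each j ≥ 1, the map

(z^j)/(z^{j+1}) → (z^{j−1})/(z^j)

induced by δ sends az^j to j·a·δz·z^{j−1}, so it is bijective. Hence the equation Xτ = 1 has a unique solution τ in the z-adic completion that vanishes on C. This solution is z^{q+1} times a unit.

By uniqueness, the local solutions are invariant under the local groups and glue. Pulling back to S gives a formal function τ along Γ, whose divisor N₁ is effective with support Γ. The functions τ⁻¹,…,τ^{−j} define j linearly independent sections of 𝒪_S(jN₁)/𝒪_S. Therefore

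h⁰(jN₁) ≥ j + 1 − h¹(𝒪_S).

This contradicts the first assumption and proves the claim.

All components of Γ are thus invariant and polar. Apply (7) on S with Θ = Γ, and sum with the coefficients of N. This gives 0 = Q·N ≥ K_S·N, so K_S·N = 0. With Θ = Γ + E the same sum gives 0 ≥ E·N, so E does not meet Γ. ∎

We also need an elementary fact, valid over any field.

**Lemma 9.** Let Z be a negative definite curve on a smooth projective surface, and let H be an effective divisor. Consider rational functions whose poles are bounded by H along all curves that meet Z but are not contained in Z. Their pole orders along Z are uniformly bounded.

*Proof.* We may assume that H and Z have no common component. Let Σ cᵢZᵢ be the part of div f supported on Z. From div f·Zⱼ = 0 we get Σ cᵢ Zᵢ·Zⱼ ≤ H·Zⱼ for all j. The inverse of the matrix (Zᵢ·Zⱼ) has nonpositive entries. So the cᵢ are bounded below. ∎

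## 5. Proofs of the structure theorems

We first record a dichotomy. Let Z be a curve on S whose components have height zero. They are orthogonal to the nonzero nef class α, so Z is negative semidefinite by the Hodge index theorem. Over k̄, each connected component Γ of Z is therefore of one of two kinds:

- Γ is negative definite; or
- Γ is the support of an effective divisor N orthogonal to all its components. In this case h⁰(jN) = 1 for all j ≥ 1, by (1).

**Proof of Theorem 2.** Choose a model on which (1:f₁:…:fₙ) is a morphism, and let H be the pull-back of the hyperplane at infinity. The morphism is birational onto its image, so H² > 0. Since the fᵢ are entire, ν(H) = 0. Apply Proposition 7 with supp H ⊂ D.

Let Z be the union of supp Q and the non-invariant components of H. The latter have m = ν = 0, so every component of Z has height zero.

Suppose that Z is not negative definite, and take Γ and N of the second kind. They satisfy the assumptions of Proposition 8. By the Hodge index theorem H·N > 0, so some component E of H has E·N > 0. This curve meets Γ and is not contained in it. It is therefore not in Z, so it is invariant. Since Γ + E ⊂ D is snc, this contradicts Proposition 8.

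So Z is negative definite. Outside Z, the derivation X is regular and all components of H are invariant. Hence all the functions X^jfᵢ have poles bounded by H outside Z. By Lemma 9 they lie in one finite-dimensional k-space H⁰(S, H + bZ). A linear relation among fᵢ, Xfᵢ, X²fᵢ, … is the required equation. ∎

**Proof of Theorem 3.** Take the model of Proposition 7, pass to k̄, and apply the dichotomy to Z = supp Q.

Contract the negative definite connected components to normal points of an algebraic space [Ar]. By normality X is regular at these points.

A regular derivation preserves the maximal ideal of a normal surface singularity. Otherwise, by Zariski's lemma [Za, Lemma 4], the completed local ring would be R[[z]] with R normal of dimension one, and so would be regular. Thus X lifts to the blow-up of a singular point. It also lifts to the normalization [Se].

Normalized blow-ups resolve the singularities [Li], and a smooth proper algebraic space of dimension two is projective. We obtain a smooth projective model on which the negative definite connected components of the polar locus have disappeared. If no pole remains, we are in case 1.

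Otherwise choose a remaining connected component, with its divisor N. Then K_S·N = 0 by Proposition 8, and every polar curve is orthogonal to N. Successively contract all (−1)-curves orthogonal to N. This preserves these two properties, as well as N² = 0 and h⁰(jN) = 1.

Every K_S-negative extremal ray is now generated by a (−1)-curve or a fibre of a ruling, and N has degree at least one on it. Indeed, a fibre of a ruling orthogonal to N would be proportional to N, contradicting K_S·N = 0. By the cone theorem, K_S + 3N is nef. It is orthogonal to N, so K_S ≡ cN for some c ∈ ℚ by the Hodge index theorem.

Suppose c ≥ 0. For small rational η > 0, log abundance for surfaces [Fu] shows that K_S + ηN is semiample. It defines a fibration, and N is a rational multiple of a fibre. This contradicts h⁰(jN) = 1.

So c < 0. Then −K_S is nef and numerically nontrivial, and K_S² = 0. Hence S is rational or a ℙ¹-bundle over an elliptic curve. The second possibility is case 3.

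If S is rational, Riemann–Roch gives a divisor Y ∈ |−K_S|. Suitable positive multiples of Y and N are linearly equivalent, hence equal. In particular h⁰(−jK_S) = 1 for all j ≥ 1. Before the last contractions there was no second connected polar component: it would support a divisor disjoint from N and linearly equivalent to a multiple of N. So X is regular outside Y, which is case 2. ∎

**Proof of Corollary 4.** We may assume f is transcendental. The field L = ℂ(t,f,f′,f″) is closed under differentiation and has transcendence degree at most 2 over ℂ(t). By Theorem 2, f satisfies a monic linear equation with coefficients in k.

Each coefficient satisfies a first-order algebraic differential equation over ℂ(t). So it has finite order, by Gol'dberg's theorem [Go]. By the standard minimum modulus estimate, there is c such that all coefficients are bounded by exp(|t|^c) for large t outside a family of discs whose radii have finite sum.

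Some ray eventually avoids these discs. For large r, so does some circle |t| = ρ with r ≤ ρ ≤ r+1. Gronwall's inequality along the ray and then around the circle gives log M(r,f) ≤ exp(r^{c+1}) for large r. ∎

## 6. Proof of Theorem 1

The following lemma is classical.

**Lemma 10.** Let X be an algebraic vector field on an irreducible affine variety. If X is complete on all trajectories through a nonempty Euclidean open set, then X is complete.

*Proof.* Let xᵢ be affine coordinates. On a resolution of the variety, the functions j⁻¹ log maxᵢ|X^jxᵢ/j!| are plurisubharmonic or identically −∞. They are locally uniformly bounded above, by Cauchy's existence theorem. They tend to −∞ on an open set, so no subsequence converges in L¹_loc. By the compactness theorem for plurisubharmonic functions, they tend to −∞ everywhere. So the Taylor series of every solution has infinite radius of convergence. ∎

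The variety W is irreducible and invariant under X = ∂/∂t + Σ Fᵢ ∂/∂xᵢ. Restriction to the graph identifies ℂ[W] with ℂ[t,γ₁,…,γₙ], and X with d/dt. If γ is polynomial, W is its graph and there is nothing to prove.

Otherwise put k₀ = ℂ(t) and L = ℂ(W). By Theorem 2, the k-span M of all the X^jγᵢ is finite-dimensional.

**Claim.** There are a finite set Φ ⊂ ℂ and a nonempty Zariski open set W° ⊂ W such that solutions starting in W° continue analytically along every path in ℂ∖Φ.

*Proof.* If k is algebraic over k₀, then k = k₀, since an algebraic function that is meromorphic on ℂ is rational. The linear equations of Theorem 2 are identities on W, so the claim follows.

Otherwise k is the function field of a smooth projective curve V over k₀. The extension k/k₀ is admissible, and its own field of small functions is k₀. By Lemma 6, X is regular on V, and

(8) if φ ∈ k has finitely many poles in ℂ, its poles on V are invariant.

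Consider the X-stable sheaf 𝓜 = Σ_{i,j} 𝒪_V·X^jγᵢ, whose generic fibre is M. For some d, the terms with j ≤ d span M. Outside a finite subset of V, the sheaf they generate contains the X^{d+1}γᵢ. There it is X-stable, so it equals 𝓜.

We show that the stalk 𝓜_p is finitely generated at every non-invariant point p. Choose a smooth projective surface S over k₀ with function field L, on which π: S → V and (1:γ₁:…:γₙ) are morphisms. Let H be the pull-back of the hyperplane at infinity. The fibres of π are connected, since k is algebraically closed in L.

Take φ ∈ k with a pole at p and no other pole on V. Suppose that π⁻¹(p) ⊂ supp H. Then φ is regular on S∖supp H, which is proper over Spec k₀[γ]. So φ is integral over k₀[γ], and therefore has finitely many poles in ℂ. This contradicts (8).

Hence the components of π⁻¹(p) contained in H form a proper part Z of a connected fibre, and Z is negative definite. The functions X^jγᵢ lie in k₀[γ], so they have poles only on H. Their pole orders along the components of H that dominate V are bounded, because dim_k M < ∞. By Lemma 9, their pole orders along Z are bounded too. Thus 𝓜_p ⊂ (π_*𝒪_S(bH))_p for some b, and 𝓜_p is finitely generated.

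So 𝓜 is a vector bundle on the complement V° of finitely many invariant points. Spread these data out over ℂ∖Φ, for a suitable finite set Φ. We obtain a smooth proper family 𝒱 → ℂ∖Φ with a regular vector field X lifting ∂/∂t and tangent to 𝒱∖𝒱°. By properness, trajectories in 𝒱° continue along every path in ℂ∖Φ, and they remain in 𝒱°.

Cover 𝒱° by finitely many open sets carrying frames e = (e₁,…,e_ρ) of 𝓜, with eⱼ ∈ L. On each of them

Xe = Ge and γᵢ = Σ bᵢⱼeⱼ,

where G, the bᵢⱼ and the changes of frame are regular. Choose W° so that the rational map W ⇢ 𝒱° and all the eⱼ are regular on it. Along a solution starting in W°, the vector e satisfies a linear system. Its coefficients stay holomorphic as the projected trajectory is continued in 𝒱°. So e continues along every path in ℂ∖Φ, and hence so does the solution. ∎

The graph of γ meets W° at some point (t₀,γ(t₀)). Choose a disc centred at t₀ that contains Φ. Since γ is entire, every solution starting sufficiently near this point is holomorphic on the disc. By the claim, those starting in W also continue along every ray leaving the disc, so they are entire. Lemma 10 shows that X is complete on W.

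In (a), we have W = ℂ³. For (b), embed the surface in ℂⁿ and extend the field to a polynomial field. Then dim W ≤ 3, and the projection of W contains a nonempty Zariski open subset of the surface. Apply Lemma 10 once more. ∎

## 7. Proof of Theorem 5

Let 𝒞 be the set of entire vector fields conjugate to ∂/∂z by a holomorphic automorphism of ℂ². These fields are complete and have no zeros. Each of their trajectories is the zero set of an entire function. Write φ^Y for the flow of Y.

**Lemma 11.** Let O ⊂ ℂ² be open and nonempty. Every Y ∈ 𝒞 is a locally uniform limit of fields in 𝒞 whose trajectory through the origin meets O.

*Proof.* Choose global coordinates, centred at the origin, in which Y = ∂/∂z. Take (z₀,w₀) ∈ O with w₀ ≠ 0, and put c = w₀/(2πi). The fields

Y_ε = (1 − εz) ∂/∂z + cε²z ∂/∂w

tend to Y as ε → 0. The functions ζ = z + w/(cε) and η = (1 − εz)e^{εζ} are global coordinates with Y_εζ = 1 and Y_εη = 0. So Y_ε ∈ 𝒞.

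The solution through the origin is z(t) = (1 − e^{−εt})/ε, w(t) = cε(t − z(t)). Its value at t = z₀ + 2πi/ε tends to (z₀,w₀). ∎

Let O₁, O₂, … be a basis of nonempty open subsets of ℂ². We construct fields Yⱼ ∈ 𝒞, increasing closed balls Bⱼ centred at 0 of radius at least j, numbers rⱼ ≥ j, and points qⱼ with |qⱼ| < 1, such that:

- (Aⱼ) the solution through 0 stays in the interior of Bⱼ for |t| ≤ rⱼ, and meets Oⱼ at one such time;
- (Eⱼ) φ₁^{Yⱼ}(qⱼ) ∉ Bⱼ.

Start with Y₀ = 2∂/∂z, q₀ = 0 and the unit ball B₀, regarding (A₀) as void.

Given stage j, choose ηⱼ > 0, with ηⱼ ≤ η_{j−1}/2 if j ≥ 1. Take it so small that every entire field within 2ηⱼ of Yⱼ on Bⱼ satisfies (Aⱼ) and has no zero in Bⱼ.

By Lemma 11, choose Y ∈ 𝒞 within ηⱼ/2 of Yⱼ on Bⱼ, such that its trajectory Λ through 0 meets O_{j+1} and φ₁^Y(qⱼ) ∉ Bⱼ. Choose q ∉ Λ near qⱼ, with |q| < 1 and a = φ₁^Y(q) ∉ Bⱼ. Then a ∉ Λ. Choose r_{j+1} and B_{j+1} so that Y satisfies (A_{j+1}), and put

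K = Bⱼ ∪ {φ_t^Y(0) : |t| ≤ r_{j+1}}.

The point a is outside the polynomial hull of K. To see this, multiply an equation of Λ by a high power of a linear function whose modulus is larger at a than on Bⱼ.

By Andersén–Lempert theory [Fo], a point outside a polynomially convex compact subset of ℂ² can be moved to any other such point by an automorphism arbitrarily close to the identity on that set. So there is an automorphism Ψ, arbitrarily close to the identity on a fixed neighbourhood of K, with Ψ(a) ∉ B_{j+1}.

Put Y_{j+1} = Ψ_*Y and q_{j+1} = Ψ(q). Then (E_{j+1}) holds. For Ψ close enough to the identity, (A_{j+1}) also holds, |q_{j+1}| < 1, and |Y_{j+1} − Yⱼ| < ηⱼ on Bⱼ.

The Yⱼ converge locally uniformly to an entire field Y_∞ without zeros that satisfies every (Aⱼ). Its solution through 0 is therefore entire, with dense image.

Suppose Y_∞ were complete. Its trajectories starting in the closed unit ball would stay in a compact set for 0 ≤ t ≤ 1. By continuous dependence, those of Yⱼ would stay in a fixed compact set for all large j. This contradicts (Eⱼ). ∎
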